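# Donkin's tilting module conjecture fails in type A in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove Donkin's tilting module conjecture for $SL_n$ in every positive characteristic $p$. It fails for $SL_6$ when $p=3$, and for $SL_p$ whenever $p\ge13$. We also disprove the remaining direction of Donkin's good $p$-filtration conjecture, again for every $p$. The proofs start from Achar and Sobaje's description of Steinberg quotients as stalks of parity sheaves.

## 1. The problems and the results

Let $G$ be a simply connected simple group over an algebraically closed field $\Bbbk$ of characteristic $p>0$. Write $h$ for its Coxeter number, $G_1$ for its Frobenius kernel, $L(\lambda)$ and $T(\lambda)$ for its simple and indecomposable tilting modules, and $\mathrm{St}=L((p-1)\rho)$. In 1990 Donkin conjectured the following.

**(T)** For every restricted $\lambda$, the module $T((p-1)\rho+\lambda)$ is indecomposable over $G_1$.

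**(S)** For every restricted $\mu$, the module $\mathrm{St}\otimes L(\mu)$ has a good filtration.

Statement (T) is the tilting module conjecture [D]. Statement (S) is equivalent to the "only if" direction of his conjecture that $M$ has a good $p$-filtration if and only if $\mathrm{St}\otimes M$ has a good filtration.

**Previous results.** The following are the best results known to me. I have not been able to search the literature.

- (T) holds for $p\ge2h-2$ by work of Jantzen and Donkin. Bendel, Nakano, Pillen and Sobaje proved it for $p\ge 2h-4$, and for $SL_n$ with $n\le4$ [B3, B5].
- The same authors found counterexamples to (T) in every type except $A_n$ and $B_2$ [B2, B4]. All have $p\in\{2,3\}$ and $p<h$. Type A remained open, as did the case $p\ge h$.
- (S) holds for $p\ge2h-2$ [A, KN], and more generally for $p\ge2h-4$ and in rank two [B1]. The "if" direction of the filtration conjecture was disproved in [B2]. No counterexample to (S) was known in any type.

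**Theorem A.** *Statement (T) is false for $SL_n$ if $p$ is odd and $n\ge2p$, and if $p=2$ and $n\ge8$.*

**Theorem B.** *If $p\ge13$, then (T) is false for $SL_n$ for all $n\ge p$. In particular, it fails with $p=h$.*

**Theorem C.** *Let $p$ be any prime, $q\ge4p$ a power of $p$, and $n=p(3q-1)$. Then the $SL_n$-module*
$$\mathrm{St}\otimes L\big((p-1)\rho-\omega_{q+p-1}\big)$$
*has no good filtration. Thus (S) is false in every characteristic.*

For example, Theorem C applies to $SL_{46}$ with $p=2$ and the weight $\rho-\omega_9$. We do not decide the range $h<p<2h-4$, nor the weaker Humphreys–Verma conjecture that projective indecomposable $G_1$-modules lift to $G$.

**Method and credit.** Achar and Sobaje [AS] show that dividing a tilting character by $\operatorname{ch}\mathrm{St}$ gives the stalks of a parity sheaf. We use this to compute parts of $G_1$-socles geometrically. A Fourier transform then reduces the computation to intersection numbers on a toric variety with an action of $S_n$.

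Three other ideas are borrowed. Detecting $G_1$-summands by tensoring with large Steinberg modules is due to Sobaje [S]. The Fourier transform appears as a Schur functor in Mautner's work [M]. Producing torsion from Euler classes follows Williamson and McNamara.

**Reductions.** Both statements pass to Levi subgroups. For (T), see [D, B4]. For (S), truncate to the weights congruent to the highest weight modulo the Levi root lattice, and use [J, II.2.11, II.5.21]. So it suffices to treat the smallest $n$ in each theorem.

We may also replace $SL_n$ by $GL_n$. Simple, tilting and indecomposable $G_1$-injective modules restrict to modules of the same kind, and good filtrations are detected on $SL_n$.

From now on $G=GL_n$, with natural module $V$. We put
$$\rho=(n-1,\dots,0),\qquad \omega_k=(1^k,0^{n-k}),\qquad Q_\lambda=T((p-1)\rho+\lambda),\qquad \mathrm{St}_s=L((p^s-1)\rho).$$

## 2. Results that we use

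### Representations

The following facts are standard [J, II.10, II.11, II.E].

**(R1)** Tilting modules are determined by their characters. They are closed under tensor products, summands and duals, and $\operatorname{Ext}^1_G$ vanishes between them. The contravariant duality $\tau$ fixes simple and tilting modules. The module $Q_\lambda$ is a summand of $\mathrm{St}\otimes T(\lambda)$, so it is projective and injective over $G_1$. If $N$ is tilting, so is $Q_\lambda\otimes N^{(1)}$.

**(R2)** Let $\lambda$ be restricted. The $G_1$-injective hull of $L((p-1)\rho+w_0\lambda)$ is also its projective cover, and is a $G_1$-summand of $Q_\lambda$. Its character is $\operatorname{ch}\mathrm{St}$ times a symmetric Laurent polynomial with nonnegative coefficients and highest term $e^\lambda$. If this summand is all of $Q_\lambda$, then
$$Q_{\lambda+p\nu}\cong Q_\lambda\otimes T(\nu)^{(1)}\quad\text{for all dominant }\nu.$$

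**(R3)** The functor $\operatorname{Hom}_{G_1}(\mathrm{St},-)^{(-1)}$ preserves tilting modules.

**(R4)** For finite-dimensional $N$, the module $\mathrm{St}_s\otimes N$ is tilting for $s\gg0$. This follows from the tensor identity and Kempf vanishing, applied to $N$ and $\tau N$.

### Sheaves

Varieties are complex and sheaves have coefficients in $\Bbbk$. Let $\mathcal O=\mathbb C[[\zeta]]$, and let $\mathrm{Gr}$ be the affine Grassmannian of lattices in $\mathbb C((\zeta))^n$. Fix
$$n>k_1>\dots>k_g>0,\qquad g<p,\qquad \epsilon=\omega_{k_1}+\dots+\omega_{k_g}.$$
Let $\mathrm{Fl}$ parametrize the lattice chains
$$\zeta\Lambda\subset\Lambda_1\subset\dots\subset\Lambda_g\subset\Lambda,\qquad \dim\Lambda/\Lambda_b=k_b.$$
The map $\pi:\mathrm{Fl}\to\mathrm{Gr}$ remembering $\Lambda$ is a partial flag bundle. Let $d$ be its relative dimension.

We label the torus-fixed points of $\mathrm{Fl}$ by the weights $\mu=p\nu+\epsilon'$, where $\nu\in\mathbb Z^n$ and $\epsilon'\in S_n\epsilon$. The corresponding chain has $\Lambda=\zeta^\nu\mathcal O^n$, and $\Lambda_b$ is obtained by multiplying by $\zeta$ the coordinates with $\epsilon'_i\ge b$. Dominant labels index the $GL_n(\mathcal O)$-orbits.

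Parity complexes are taken to be $GL_n(\mathcal O)$-equivariant. Let $\mathcal E_\lambda$ be the indecomposable one for the orbit $\lambda$, and put
$$\operatorname{ch}\mathcal P=\sum_\mu\dim H^*(\mathcal P_\mu)\,e^\mu.$$

**Theorem 2.1** ([AS, Theorem 1.2]). *We have $\operatorname{ch}Q_\lambda=\operatorname{ch}\mathrm{St}\cdot\operatorname{ch}\mathcal E_\lambda$.*

This theorem builds on [RW2, RW3]. It requires $p$ to be good, which always holds for $GL_n$.

To match the notation of [AS], set $\zeta=z^p$ and $\Lambda_b=\Lambda$ for $b>g$. Sending a chain to $\bigoplus_{i=0}^{p-1}z^i\Lambda_{i+1}$ identifies $\mathrm{Fl}$ with a union of components of their fixed locus, and preserves labels. Their étale stalk dimensions agree with ours because both are given by $p$-Kazhdan–Lusztig polynomials [RW1, Part III].

Parity is preserved by convolution, and by pullback and pushforward along projections of partial affine flag varieties [JMW1, §4.1]. For $GL_n$ and every $p$, the indecomposable parity sheaves on $\mathrm{Gr}$ are, up to shift, the perverse sheaves $\mathcal T(\nu)$ corresponding to $T(\nu)$ under geometric Satake. Their total stalk dimensions are the weight multiplicities of $T(\nu)$ [JMW2]. It follows that
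$$\operatorname{ch}(\mathcal T(\nu)\star\mathcal P)=\operatorname{ch}T(\nu)^{(1)}\cdot\operatorname{ch}\mathcal P.\tag{1}$$
Indeed, for even complexes total stalk dimensions are Euler characteristics, and these can be computed on the torus-fixed points of the convolution fibres.

## 3. Computing Frobenius kernel socles from sheaves

For a parity complex $\mathcal P=\bigoplus\mathcal E_{\lambda_i}[m_i]$ on $\mathrm{Fl}$, put $M(\mathcal P)=\bigoplus Q_{\lambda_i}$. Also put
$$Q=Q_\epsilon,\qquad L=L((p-1)\rho+w_0\epsilon).$$

The orbit $\epsilon$ is the closed fibre $\pi^{-1}(\mathcal O^n)$, so $\operatorname{ch}\mathcal E_\epsilon$ is a single orbit sum. By Theorem 2.1 and (R2), $Q$ is the $G_1$-injective hull of $L$, and $Q_{\epsilon+p\nu}\cong Q\otimes T(\nu)^{(1)}$. Comparing characters gives
$$\mathcal E_{\epsilon+p\nu}\cong\pi^*\mathcal T(\nu)\quad\text{up to shift}.\tag{2}$$

For a direct sum $M$ of modules $Q_\lambda$, define
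$$\Phi(M)=\operatorname{Hom}_{G_1}(L,M)^{(-1)},\qquad \operatorname{sp}(M)=\bigoplus_\nu T(\nu)^{\oplus m_\nu},$$
where $m_\nu$ is the multiplicity of $Q_{\epsilon+p\nu}$ as a summand of $M$. Since $\Phi(Q\otimes N^{(1)})=N$, the module $\operatorname{sp}(M)$ is a summand of $\Phi(M)$.

**Lemma 3.1.** *For $s\gg0$, we have $\operatorname{sp}(M\otimes\mathrm{St}_s^{(1)})\cong\Phi(M)\otimes\mathrm{St}_s$.*

*Proof.* Put $M'=M\otimes\mathrm{St}_s^{(1)}$ and $N=\Phi(M')=\Phi(M)\otimes\mathrm{St}_s$. The restriction map
$$\operatorname{Hom}_{G_1}(Q,M')^{(-1)}\longrightarrow N$$
is onto because $M'$ is $G_1$-injective. It is the corresponding map for $M$, tensored with $\mathrm{St}_s$. By (R4), its kernel and $N$ are tilting for $s\gg0$, so it splits.

A splitting gives a $G$-map $i:Q\otimes N^{(1)}\to M'$ that is bijective on the $L$-isotypic parts of the $G_1$-socles. Over $G_1$, it is therefore a split injection whose complement has no summand $Q$. So $i$ is also bijective on the $L$-isotypic parts of the $G_1$-heads.

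By duality, $\tau i:M'\to Q\otimes N^{(1)}$ is bijective on those parts of the heads too. Hence $(\tau i)\circ i$ is an automorphism, and $Q\otimes N^{(1)}$ is a $G$-summand of $M'$. Its complement is killed by $\Phi$, hence by $\operatorname{sp}$. ∎

Choose a polynomial $\xi$ of cohomological degree $2d$ in the equivariant Chern classes of the bundles $\Lambda/\Lambda_b$, restricting to the point class on each fibre of $\pi$. Using geometric Satake, define
$$\mathbb H(\mathcal P)=\bigoplus_j{}^p\!H^j(\pi_*\mathcal P),\qquad \Psi(\mathcal P)=\operatorname{im}\big(\xi:\mathbb H(\mathcal P)\to\mathbb H(\mathcal P)\big).$$
Since $\pi_*\mathcal P$ is parity, it is the sum of its shifted perverse cohomology sheaves, and $\mathbb H(\mathcal P)$ is a graded tilting module.

By Leray–Hirsch, $\mathbb H(\pi^*\mathcal T(\nu))$ lies in degrees $0,\dots,2d$. The unit and trace maps identify its bottom and top pieces with $T(\nu)$, and $\xi$ is an isomorphism between them. Thus
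$$\Psi(\pi^*\mathcal T(\nu))=T(\nu),\ \text{ and }\ \mathbb H(\pi^*\mathcal T(\nu))\to\Psi(\pi^*\mathcal T(\nu))\text{ splits}.\tag{3}$$

**Lemma 3.2.** *Suppose that some composite*
$$T(\nu)\xrightarrow{a}\mathbb H^j(\mathcal P)\xrightarrow{\xi}\mathbb H^{j+2d}(\mathcal P)\xrightarrow{b}T(\nu)$$
*is invertible. Then $\pi^*\mathcal T(\nu)[-j]$ is a summand of $\mathcal P$.*

*Proof.* Lift $a$ and $b$ using a decomposition of $\pi_*\mathcal P$. Since $\pi^!=\pi^*[2d]$, adjunction gives maps
$$\pi^*\mathcal T(\nu)\xrightarrow{a'}\mathcal P[j]\xrightarrow{b'}\pi^*\mathcal T(\nu).$$
Cup product with $\xi$ commutes with morphisms, so
$$b\xi a=\mathrm{trace}\circ\xi\circ\pi_*(b'a')\circ\mathrm{unit}.$$
Therefore $b'a'$ acts invertibly on $\mathbb H^0(\pi^*\mathcal T(\nu))$, and is not nilpotent. By (2), it lies in a finite-dimensional local endomorphism algebra. So it is invertible. ∎

**Proposition 3.3.** *We have $\operatorname{ch}\Phi(M(\mathcal P))=\operatorname{ch}\Psi(\mathcal P)$.*

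*Proof.* Let $\mathcal P_s=\mathcal T((p^s-1)\rho)\star\mathcal P$. By (1) and (R1), $M(\mathcal P_s)\cong M(\mathcal P)\otimes\mathrm{St}_s^{(1)}$.

Left convolution commutes with $\pi_*$. It also commutes with $\xi$, because the bundles $\Lambda/\Lambda_b$ are equivariant for the whole loop group. So $\mathbb H(\mathcal P_s)=\mathrm{St}_s\otimes\mathbb H(\mathcal P)$, with $\xi$ acting on the second factor. For $s\gg0$, the kernel, image and cokernel of $\xi$ are tilting by (R4).

Write $\mathcal P_s=\mathcal P'\oplus\mathcal P''$, where $\mathcal P'$ collects all summands of the form (2). On $\mathbb H(\mathcal P'')$, the kernel, image and cokernel of $\xi$ are again tilting. Hence the image splits off both the source and the target. Lemma 3.2 now forces $\Psi(\mathcal P'')=0$.

By (3) and Lemma 3.1,
$$\mathrm{St}_s\otimes\Psi(\mathcal P)\cong\Psi(\mathcal P')\cong\operatorname{sp}(M(\mathcal P_s))\cong\mathrm{St}_s\otimes\Phi(M(\mathcal P)).$$
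Take characters and cancel $\operatorname{ch}\mathrm{St}_s$. ∎

**Corollary 3.4.** *Let $\mathcal P$ be a parity complex on $\mathrm{Fl}$.*

1. *If (T) holds, then the surjection $\mathbb H(\mathcal P)\to\Psi(\mathcal P)$ splits.*
2. *If $\mathrm{St}\otimes L$ has a good filtration, then $\operatorname{ch}\Psi(\mathcal P)$ is the character of a tilting module that has $\operatorname{sp}(M(\mathcal P))$ as a summand.*

*Proof.* (1) We may assume $\mathcal P=\mathcal E_\lambda$. If $\lambda=\epsilon+p\nu$ with $\nu$ dominant, use (3). Otherwise, write $\lambda=\lambda^0+p\nu$ with $\lambda^0$ restricted and $\nu$ dominant. Then $\lambda^0\not\equiv\epsilon\pmod p$, so (T) and (R2) give $\Phi(Q_\lambda)=0$. By Proposition 3.3, $\Psi(\mathcal P)=0$.

(2) The module $\mathrm{St}\otimes L$ is $\tau$-self-dual, hence tilting. So is $\mathrm{St}\otimes L^*$, because $\mathrm{St}^*$ is a determinant twist of $\mathrm{St}$.

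Since $\mathrm{St}$ is a summand of $\mathrm{St}^*\otimes\mathrm{St}\otimes\mathrm{St}$, the module $M(\mathcal P)$ is a summand of $\mathrm{St}^*\otimes\mathrm{St}\otimes N$ for some tilting $N$. Hence $\Phi(M(\mathcal P))$ is a summand of
$$\operatorname{Hom}_{G_1}(\mathrm{St},\mathrm{St}\otimes L^*\otimes N)^{(-1)},$$
which is tilting by (R3). Now apply Proposition 3.3. ∎

## 4. A family of test complexes

### 4.1. Statement

Fix a partition $\kappa$ with $c\ge1$ nonzero parts, of $g<p$ distinct sizes. Fix $r\ge c$, and assume
$$\kappa_1+r<n,\qquad D:=n-1-|\kappa|\ge1.$$
Let $0=c_0<c_1<\dots<c_g=c$ delimit the blocks of equal parts of $\kappa$. We apply Section 3 with
$$k_b=\kappa_{c_b}+r-c_b.$$

Let $R$ be the ring of polynomials over $\Bbbk$ in $t,u_1,\dots,u_n,\theta_1,\dots,\theta_c$ that are symmetric within each block of $\theta$'s. All variables have degree one, and $S_n$ permutes the $u_s$. Let $\sigma_b$ be the sum of the $\theta_i$ in block $b$.

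For block-symmetric $\psi=\sum_\beta\psi_\beta\theta^\beta$ and $0\le N\le r$, put
$$P_\psi(N)=\sum_\beta\psi_\beta\,s_{\kappa+\beta}(1^N,0^{r-N}).$$
Here Schur polynomials in $r$ variables, indexed by compositions, are defined by the usual quotient of alternants. Define $\ell:R_D\to\Bbbk$ by
$$\ell\big(\phi(t,u)\psi(\theta)\big)=\sum_{I\subset[n],\ |I|\le r}(-1)^{|I|}\,\phi(1,\mathbf 1_I)\,P_\psi(r-|I|),\tag{4}$$
where $\mathbf 1_I$ is the indicator vector of $I$. Finally, put
$$A_j=R_j/\{a:\ell(aR_{D-j})=0\},\qquad A=\bigoplus_{j=0}^DA_j.$$
Let $M_j$ be the permutation $\Bbbk S_n$-module on the $j$-subsets of $[n]$.

**Proposition 4.1.**

1. *If (T) holds for $GL_n$, then $A_1^{S_n}$ is spanned by the images of $t,\sigma_1,\dots,\sigma_g$ and $\sum_su_s$.*
2. *Suppose that $\mathrm{St}\otimes L$ has a good filtration, that $2r<n$, and that $\ell(t^D)\ne0$. Suppose also that $A$ has the same composition factors, with multiplicity, as $\bigoplus_{j\le r}M_j^{\oplus m_j}$. Then*
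$$\bigoplus_{j\le r}(\wedge^jV\otimes\wedge^{n-j}V)^{\oplus m_j}$$
*has at least $D+1$ summands isomorphic to $\det$.*

The rest of this section proves the proposition.

### 4.2. The parity complex

Let $X$ parametrize a point $(\Lambda_\bullet,\Lambda)\in\mathrm{Fl}$ together with lattices
$$\Lambda\subset U_1\subset\dots\subset U_g\subset B\subset B'\subset\mathcal O^n.$$
We require their quotients by $\Lambda$ to have dimensions $c_1,\dots,c_g,r,r+1,n$, and we impose
$$\zeta\mathcal O^n\subset B,\qquad\zeta B'\subset\Lambda,\qquad\zeta U_b\subset\Lambda_b.$$
Let $\mathcal P$ be the pushforward of $\Bbbk_X$ to $\mathrm{Fl}$.

Starting from $\mathcal O^n$, we can build $X$ by the following steps.

1. Insert $B$ and $B'$, then forget $\mathcal O^n$.
2. Insert $\Lambda$ and $U_\bullet$, then forget $B$ and $B'$.
3. For $b=g,\dots,1$, insert $\Lambda_b$ between $\zeta U_b$ and $\Lambda_{b+1}$, then forget $U_b$. This is possible because $k_b+c_b<n$.

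At each stage the retained lattices form a periodic chain. So $\mathcal P$ is obtained from a skyscraper by pullbacks and pushforwards along projections of partial affine flag varieties. In particular, it is parity.

The complex $\pi_*\mathcal P$ is supported on the sublattices of colength $n$ in $\mathcal O^n$. Lusztig's map $x\mapsto(\zeta-x)\mathcal O^n$ identifies the nilpotent cone $\mathcal N\subset\mathfrak g=\mathfrak{gl}_n(\mathbb C)$ with an open subset of this variety. The skyscraper at $0$ corresponds to $\det$.

Over $\mathcal N$, identify $\mathcal O^n/\Lambda$ with $\mathbb C^n$ using constant vectors, so that $\zeta$ acts as $x$. Identify $\mathbb C^n$ with $\Lambda/\zeta\Lambda$ by $v\mapsto(\zeta-x)v$. For $v\in\ker x$, the second identification sends $v$ to $\zeta v$.

Let $Z$ be the smooth projective variety of pairs of flags in $\mathbb C^n$,
$$W_{c_1}\subset\dots\subset W_{c_g}\subset W_r\subset W_{r+1},\qquad H_1\subset\dots\subset H_g,$$
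with $\dim W_i=i$, $\operatorname{codim}H_b=k_b$ and $W_{c_b}\subset H_b$. The identifications above show that $X|_{\mathcal N}$ is the vector bundle
$$\mathcal V=\operatorname{Hom}(\mathbb C^n/W_{r+1},W_r)\subset\mathfrak g\times Z.$$
The class $\xi$ becomes the pullback of the point class on the variety of flags $H_\bullet$.

### 4.3. Fourier transform

The Fourier–Sato transform on monodromic complexes is an equivalence, and it is perverse exact when suitably normalized. It commutes with proper pushforward along the base and with the action of even cohomology classes of the base. Up to shift, it sends the constant sheaf on a subbundle to the constant sheaf on its annihilator [KS, §§3.7, 10.3; M].

Define an exact functor $\mathcal S$ on polynomial $G$-modules of degree $n$ as follows. Take the Satake sheaf, restrict it to $\mathcal N$, apply the Fourier transform on $\mathfrak g$, and restrict to the regular semisimple locus $\mathfrak g^{rs}$.

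Under the trace form,
$$\mathcal V^\perp=\{(y,W_\bullet,H_\bullet):yW_r\subset W_{r+1}\}.$$
Fix a diagonal $y$ with distinct eigenvalues, and let $\widetilde F$ be the fibre over $y$. There are towers of Grassmann bundles
$$\widetilde F\to F'\to F=\{W_r\subset W_{r+1}:yW_r\subset W_{r+1}\},$$
where the first map forgets $H_\bullet$.

We show below that $\mathcal V^\perp$ is smooth over $\mathfrak g^{rs}$. It follows that $\mathcal S$ takes $\mathbb H(\mathcal P)\to\Psi(\mathcal P)$ to the map of monodromy representations
$$H^*(\widetilde F)\longrightarrow\xi H^*(\widetilde F).\tag{5}$$

### 4.4. The variety $F$

The variety $F$ is the zero locus of a section of $\operatorname{Hom}(W_r,\mathbb C^n/W_{r+1})$. Its torus-fixed points are the coordinate flags $(I,I\cup\{j\})$, with $|I|=r$ and $j\notin I$.

At these points the section is transverse, because the eigenvalues of $y$ are distinct. The nontransverse locus is closed and torus-stable, so it is empty. This proves the smoothness assertion above.

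Write $z_s$ for the weight of the basis vector $e_s$. The tangent weights at $(I,I\cup\{j\})$ are
$$z_j-z_s\quad(s\in I),\qquad z_s-z_j\quad(s\notin I\cup\{j\}).$$
They form a basis of the root lattice. For a generic cocharacter, exactly one fixed point has all tangent weights positive. Hence $F$ is a connected smooth projective toric variety of dimension $n-1$.

Consider the subvarieties
$$E_s=\{e_s\in W_r\},\qquad E'_s=\{W_{r+1}\subset\ker e_s^*\}.$$
They are varieties of the same kind for $n-1$, so they are prime divisors. Exactly $n-1$ of them pass through each fixed point, so they are all the toric divisors.

Put $t=c_1((W_{r+1}/W_r)^*)$ and $u_s=-[E_s]$. Their equivariant restrictions to $(I,I\cup\{j\})$ are
$$t=-z_j,\qquad u_s=(z_s-z_j)\mathbf 1_I(s).$$
Comparing restrictions to fixed points, and then forgetting equivariance, gives
$$[E'_s]=t-u_s,\qquad c(W_r^*)=(1+t)^{r-n}\prod_s(1+t-u_s).\tag{6}$$
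Toric divisors generate the integral cohomology, and the Picard rank is $2n-(n-1)$. Thus $t,u_1,\dots,u_n$ generate $H^*(F)$ and form a basis of $H^2(F)$.

**Lemma 4.2.** *For homogeneous $\phi$ of degree $n-1$,*
$$\int_F\phi(t,u)=\sum_{|I|\le r}(-1)^{|I|}\phi(1,\mathbf 1_I).$$

*Proof.* It suffices to work over $\mathbb Q$. For each subset $I$, consider the rational form
$$\eta_I=\frac{\phi\big(t,((t+z_s)\mathbf 1_I(s))_s\big)}{\prod_s(t+z_s)}\,dt.$$
Its finite residues sum to $\phi(1,\mathbf 1_I)$. For $j\notin I$, the forms $\eta_I$ and $\eta_{I\cup\{j\}}$ have the same residue at $t=-z_j$. The alternating sum therefore telescopes to
$$(-1)^r\sum_{|I|=r,\ j\notin I}\operatorname{Res}_{t=-z_j}\eta_I.$$
This is the fixed-point formula for the integral. ∎

### 4.5. Identification of $A$

Interpret the $\theta_i$ in block $b$ as the Chern roots of $(W_{c_b}/W_{c_{b-1}})^*$. Then $R$ surjects onto $H^*(F')$. The ring $H^*(\widetilde F)$ is generated by $R$ and the Chern classes of the $H_b$. The positive-degree Chern classes of the $H_b$ are killed by $\xi$.

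Tautological classes are invariant under monodromy, while the divisors $E_s$ are permuted with the eigenlines of $y$. So monodromy acts through $S_n$, in the way prescribed on $R$.

The pushforward of $\xi$ from $Z$ to the variety of flags $W_\bullet$ is the class of the locus $\{W_{c_b}\subset H_b\text{ for all }b\}$, for a fixed $H_\bullet$. This locus is cut out successively and transversely by the maps $W_{c_b}/W_{c_{b-1}}\to\mathbb C^n/H_b$. By base change, the pushforward of $\xi$ from $\widetilde F$ to $F'$ is
$$e=\prod_b\ \prod_{c_{b-1}<i\le c_b}\theta_i^{k_b}.$$

On the full flag bundle of $W_r$, the monomial $\prod_{i=1}^r\theta_i^{\gamma_i+r-i}$ pushes forward to $s_\gamma(W_r^*)$. To push forward from $F'$, pass to the full flag bundle and insert a staircase monomial in each block, including the block $c<i\le r$. For $i$ in block $b$, we have
$$k_b+c_b-i=\kappa_i+r-i.$$
Hence $e\psi$ pushes forward to $\sum_\beta\psi_\beta s_{\kappa+\beta}(W_r^*)$ on $F$.

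Substituting $u=t\mathbf 1_I$ in (6) gives $c(W_r^*)=(1+t)^{r-|I|}$. Lemma 4.2 now shows that
$$\int_{\widetilde F}\xi a=\ell(a)\qquad(a\in R_D).$$
By Poincaré duality,
$$\mathcal S\Psi(\mathcal P)=\xi H^*(\widetilde F)\cong A.\tag{7}$$

### 4.6. Proof of Proposition 4.1

(1) By Corollary 3.4, the map (5) splits over $S_n$. Thus $H^2(\widetilde F)^{S_n}\to A_1^{S_n}$ is onto.

The space $H^2(\widetilde F)$ has a basis consisting of the $u_s$ and of invariant classes chosen from $t$, the $\sigma_b$ and the $c_1(H_b)$. Its invariants are spanned by these invariant classes and $\sum u_s$. The $c_1(H_b)$ map to zero, which proves the claim.

(2) For $\Lambda$ in the support of $\pi_*\mathcal P$, the operator $\zeta$ on $\mathcal O^n/\Lambda$ has square zero and rank at most $r$. So the composition factors of $\Psi(\mathcal P)$ have highest weights $(2^j,1^{n-2j},0^j)$ with $j\le r$. By unitriangularity, $\operatorname{ch}\Psi(\mathcal P)$ is an integer combination of the characters of
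$$K_j=\wedge^jV\otimes\wedge^{n-j}V,\qquad0\le j\le r.$$

Over $\mathcal N$, the Satake sheaf of $K_j$ is the pushforward of a shifted constant sheaf from the bundle $\operatorname{Hom}(\mathbb C^n/W_j,W_j)$ on the Grassmannian. The annihilator of this bundle is given by $yW_j\subset W_j$. Hence $\mathcal SK_j=M_j$.

The classes $[M_j]$ with $j<n/2$ are linearly independent. Indeed, $M_j$ contains the simple module $D^{(n-j,j)}$ once, and its other factors are $D^{(n-i,i)}$ with $i<j$ [Ja, §12]. So (7) gives
$$\operatorname{ch}\Psi(\mathcal P)=\sum_jm_j\operatorname{ch}K_j.$$

Next, let $\mathcal G$ be the pushforward of $\Bbbk_{\mathcal V^\perp}$ to $\mathfrak g$. We have $\dim\mathcal V^\perp-\dim\mathfrak g=D+d$. For $0\le j\le D$, the unit and Gysin maps give
$$\Bbbk_{\mathfrak g}\xrightarrow{t^j}\mathcal G[2j]\xrightarrow{\xi}\mathcal G[2j+2d]\xrightarrow{\int t^{D-j}}\Bbbk_{\mathfrak g}.$$
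The composite is the nonzero scalar $\ell(t^D)$.

The inverse Fourier transform turns $\Bbbk_{\mathfrak g}$ into a skyscraper at $0$. Maps to and from a skyscraper can be computed on an open neighbourhood. Taking perverse cohomology, we obtain the hypothesis of Lemma 3.2 for $T(\nu)=\det$ in $D+1$ different degrees.

By Krull–Schmidt, $\det^{\oplus(D+1)}$ is a summand of $\operatorname{sp}(M(\mathcal P))$. Corollary 3.4(2) finishes the proof. ∎

## 5. Proof of Theorem A

Put $m=p$ if $p$ is odd, and $m=4$ if $p=2$. Take
$$n=2m,\qquad\kappa=(m-1,m-1),\qquad r=3.$$
Then $g=1$, $D=1$ and $\kappa_1+r<n$.

The functions $P_1$ and $P_{\sigma_1}$ are the specializations of $s_{(m-1,m-1)}$ and $s_{(m,m-1)}$. They vanish for $N<2$, and Weyl's formula gives
$$P_1(2)=1,\qquad P_1(3)=\tfrac{m(m+1)}2,\qquad P_{\sigma_1}(2)=2,\qquad P_{\sigma_1}(3)=m(m+2).$$
By (4),
$$\ell(t)=\tfrac{m(m-3)}2,\qquad\ell(\sigma_1)=m(m-2),\qquad\ell\Big(\sum_su_s\Big)=-2m,\qquad\ell(u_s)=-1.$$

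The last value shows that $\ell$ identifies $A_1$ with the trivial module $\Bbbk$. The first three values vanish in $\Bbbk$, so $t$, $\sigma_1$ and $\sum u_s$ do not span it. By Proposition 4.1(1), (T) fails. ∎

## 6. Proof of Theorem B

Take $n=p\ge13$. We use a partition $\kappa$ of $p-3$ containing a $3\times3$ square, and set $r=c+2$. Then $D=2$, $g<p$ and $\kappa_1+r\le p-4$.

Put $a_i=s_\kappa(1^{c+i})\in\Bbbk$. The hook-content formula gives $a_0\ne0$, since all its factors lie between $1$ and $p-1$.

**Lemma 6.1.** *If $a_1=-2a_0$ and $a_2\ne a_0$, then (T) fails for $GL_p$.*

*Proof.* Formula (4), with $n=p$, gives
$$\ell(t^2)=a_2,\qquad\ell(tu_s)=\ell(u_s^2)=-a_1-a_0=a_0,\qquad\ell(u_su_{s'})=a_0\quad(s\ne s').$$
So each difference $u_s-u_{s'}$ is orthogonal to all the $u_i$. By symmetry it is also orthogonal to $t$ and the $\sigma_b$. Hence all the $u_s$ have the same image $u\in A_1^{S_n}$, and $\sum u_s$ has image $pu=0$.

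The function $P_{\sigma_b}$ is the specialization of the Schur polynomial obtained by adding a box to the first row of block $b$. The other alternants vanish. All hook lengths are less than $p$, so the hook-content formula gives
$$P_{\sigma_b}(c+i)=\gamma_b(w_b+i)\,a_i\qquad(i=0,1,2)$$
for some $\gamma_b,w_b\in\Bbbk$. Therefore
$$\ell(t\sigma_b)=\gamma_b(w_b+2)a_2,\qquad \ell(u\sigma_b)=-\gamma_b\big((w_b+1)a_1+w_ba_0\big)=\gamma_b(w_b+2)a_0.$$

Thus $a_0t-a_2u$ is orthogonal to $t$ and to every $\sigma_b$. Its pairing with $u$ is $a_0(a_0-a_2)\ne0$. So $u$ is not in the span of $t$ and the $\sigma_b$, and Proposition 4.1(1) applies. ∎

It remains to choose $\kappa$. In Frobenius notation $\kappa=(\alpha_i\mid\beta_i)$, the hook-content formula gives
$$f(N):=\frac{s_\kappa(1^{N+1})}{s_\kappa(1^N)}=\prod_i\frac{N+\alpha_i+1}{N-\beta_i}\qquad(N\ge c).$$
The hypotheses of Lemma 6.1 become
$$f(c)+2\equiv0,\qquad2f(c+1)+1\not\equiv0\pmod p.$$

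For $p\ge41$, take
$$\kappa=\Big(\tfrac{p-35}2,\,3,\,3,\,2^{12},\,1^{(p-31)/2}\Big).$$
This has size $p-3$ and $c=(p-1)/2$. Its Frobenius coordinates are $\big(\tfrac{p-37}2,1,0\mid\tfrac{p-3}2,13,0\big)$. Hence
$$f(c)=(p-18)\,\frac{p+3}{p-27}\,\frac{p+1}{p-1}\equiv-2,\qquad f(c+1)=\frac{p-17}2\,\frac{p+5}{p-25}\,\frac{p+3}{p+1}\equiv\frac{51}{10}.$$
Thus $2f(c+1)+1\equiv56/5\not\equiv0$.

The remaining primes are covered by the following table.

| $p$ | $\kappa$ | $f(c)+2$ | $2f(c+1)+1$ |
|---|---|---|---|
| 13 | $(3,3,3,1)$ | $39/2$ | $89/5$ |
| 17 | $(6,4,3,1)$ | $187/6$ | $137/5$ |
| 19 | $(8,4,4)$ | $57$ | $43$ |
| 23 | $(11,3,3,1^3)$ | $506/15$ | $223/7$ |
| 29 | $(16,3,3,1^4)$ | $290/7$ | $277/7$ |
| 31 | $(17,3,3,2,1^3)$ | $1798/35$ | $383/8$ |
| 37 | $(17,3,3,2,1^9)$ | $6586/143$ | $317/7$ |

In each row, the third entry vanishes modulo $p$ and the fourth does not. ∎

## 7. Proof of Theorem C

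Take
$$c=3p,\qquad r=4p,\qquad\kappa=((q-1)^c),\qquad n=p(3q-1).$$
Then $g=1$, $D=2p-1$ and $k_1=q+p-1$. Also $\kappa_1+r<n$ and $2r<n$.

**Step 1: the functional $\ell$.** Let $\nu$ be a partition with $|\nu|\le D$. Antisymmetrizing first over $S_c$ gives
$$P_{s_\nu}(N)=s_\lambda(1^N),\qquad\lambda=\kappa+\nu.$$
This is zero for $N<c$, and equals $s_\nu(1^c)$ for $N=c$. We claim that it is divisible by $p$ for $c<N\le r$.

Since $|\nu|<c$, we have $\lambda_c=q-1$ and $\lambda_{c+1}=0$. Consider the integer polynomial
$$\prod_{1\le i<j\le N}\frac{1-v^{\lambda_i-\lambda_j+j-i}}{1-v^{j-i}},$$
whose value at $v=1$ is $s_\lambda(1^N)$. Its numerator contains the factor $1-v^q$. Its denominator does not vanish at a primitive $q$-th root of unity, because $N\le q$. So it is divisible by the $q$-th cyclotomic polynomial, whose value at $1$ is $p$. This proves the claim.

Let $\Omega$ be the set of $p$-subsets of $[n]$. Define a ring homomorphism $\mathrm{ev}:R\to\Bbbk^\Omega$ by sending $t$ and all $\theta_i$ to $1$, and $u_s$ to the function $I\mapsto\mathbf 1_I(s)$. Formula (4) reduces to
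$$\ell(a)=(-1)^p\sum_{I\in\Omega}\mathrm{ev}(a)(I).\tag{8}$$
In particular, $\ell(t^D)=\pm\binom np\ne0$ by Lucas' theorem.

**Step 2: the composition factors of $A$.** Let $B_j(n,m)$ be the space of functions on $m$-subsets of $[n]$ given by polynomials of degree at most $j$ in the $u_s$. Then $\mathrm{ev}(R_j)=B_j(n,p)$, which is all of $\Bbbk^\Omega$ when $j\ge p$. So (8) gives
$$A_j\cong B_j(n,p),\qquad A_{D-j}\cong B_j(n,p)^*\qquad(0\le j<p).$$

We use the following known bound, which goes back to Frankl and Wilson. Over any field,
$$\dim B_j(n,m)\ge\binom nj\qquad\text{for }j\le\min(m,n-m).$$
Here is a proof. The case $j=0$ is clear. If $j=n-m$, products of the $1-u_s$ give all functions. Otherwise, restriction to the subsets avoiding $n$ maps onto $B_j(n-1,m)$, and its kernel contains $u_nB_{j-1}(n-1,m-1)$. Induction finishes the proof.

Over $\mathbb Q$, the space $B_j(n,p)$ is spanned by the $\binom nj$ squarefree monomials of degree exactly $j$. So it is the permutation representation on $j$-subsets. Consider the lattice in it spanned by the monomials of degree at most $j$. Its reduction to $\Bbbk$ surjects onto $B_j(n,p)$, and the bound shows that this is an isomorphism.

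Thus $B_j(n,p)$ has the same composition factors as the self-dual module $M_j$. Consequently $A$ has the same composition factors as $\bigoplus_{j=0}^{p-1}M_j^{\oplus2}$.

**Step 3: the contradiction.** Suppose that $\mathrm{St}\otimes L$ has a good filtration. By Proposition 4.1(2), the module
$$\bigoplus_{j=0}^{p-1}\big(\operatorname{End}(\wedge^jV)\otimes\det\big)^{\oplus2}$$
has at least $D+1=2p$ summands isomorphic to $\det$.

The module $\wedge^jV$ is simple. So, up to scalars, the only $G$-maps $\Bbbk\to\operatorname{End}(\wedge^jV)$ and $\operatorname{End}(\wedge^jV)\to\Bbbk$ are the unit and the trace. Their composite is $\binom nj$, which vanishes for $0<j<p$ because $p\mid n$. Hence the displayed module has exactly two summands isomorphic to $\det$. This is a contradiction.

As an $SL_n$-module, $L=L((p-1)\rho-\omega_{n-k_1})$. Applying the diagram automorphism gives the weight stated in Theorem C. ∎

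## References

- [A] H. H. Andersen, *p-filtrations and the Steinberg module*, J. Algebra (2001).
- [AS] P. N. Achar, P. Sobaje, *Steinberg quotients and Smith–Treumann localization*, arXiv preprint (2026).
- [B1] C. Bendel, D. Nakano, C. Pillen, P. Sobaje, *On tensoring with the Steinberg representation*, Transform. Groups (2020).
- [B2] Same authors, *Counterexamples to the tilting and (p,r)-filtration conjectures*, J. Reine Angew. Math. (2020).
- [B3] Same authors, *On Donkin's tilting module conjecture I: lowering the prime*, Represent. Theory (2022).
- [B4] Same authors, *On Donkin's tilting module conjecture II: counterexamples*, Compos. Math. (2024).
- [B5] Same authors, *On Donkin's tilting module conjecture III: new generic lower bounds*, J. Algebra (2024).
- [D] S. Donkin, *On tilting modules for algebraic groups*, Math. Z. (1993).
- [J] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., AMS (2003).
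- [Ja] G. D. James, *The Representation Theory of the Symmetric Groups*, Springer (1978).
- [JMW1] D. Juteau, C. Mautner, G. Williamson, *Parity sheaves*, J. Amer. Math. Soc. (2014).
- [JMW2] Same authors, *Parity sheaves and tilting modules*, Ann. Sci. Éc. Norm. Supér. (2016).
- [KN] T. Kildetoft, D. Nakano, *On good (p,r)-filtrations for rational G-modules*, J. Algebra (2015).
- [KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer (1990).
- [M] C. Mautner, *A geometric Schur functor*, Selecta Math. (2014).
- [RW1] S. Riche, G. Williamson, *Tilting modules and the p-canonical basis*, Astérisque 397 (2018).
- [RW2] Same authors, *A simple character formula*, Ann. H. Lebesgue (2021).
- [RW3] Same authors, *Smith–Treumann theory and the linkage principle*, Publ. Math. IHÉS (2022).
- [S] P. Sobaje, *On character formulas for simple and tilting modules*, Adv. Math. (2020).
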